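\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\FC}{FC}

\title{Asymmetry of convolution operators on locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the locally compact groups that have the same convolution operators on $L^p$ and on its dual space $L^{p'}$. For each $p\in(1,\infty)\setminus\{2\}$, these are exactly the groups with an abelian subgroup of finite index. The same characterization holds for algebras of pseudofunctions and for Fig\`a-Talamanca--Herz algebras. This settles the asymmetry problem of Eymard and Herz, with no hypothesis on the group.

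As an application, we prove that the convolution norms on $L^p$ and $L^{p'}$ are equal only for abelian groups, and we complete the isometric classification of the algebras of $p$-pseudofunctions of discrete groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The left regular representation $\lambda_p$ of a locally compact group $G$ on $L^p(G)$, for $p\in(1,\infty)$, gives rise to three classical Banach algebras. The first is the algebra of $p$-pseudofunctions
\[
F^p_\lambda(G)=\overline{\lambda_p(L^1(G))}\subseteq\B(L^p(G)).
\]
It is contained in the algebra $CV_p(G)$ of all bounded operators on $L^p(G)$ that commute with right translations. The third is the Fig\`a-Talamanca--Herz algebra $A_p(G)$, which consists of the functions $\sum_n\langle\lambda_p(\cdot)\xi_n,\eta_n\rangle$ with $\sum_n\|\xi_n\|_p\|\eta_n\|_{p'}<\infty$. See \cite{Der19} for a survey.

If $G$ is abelian, none of these algebras changes when $p$ is replaced by the conjugate exponent $p'$. For a general group, duality only turns left convolution on $L^{p'}$ into \emph{right} convolution on $L^p$. The asymmetry problem, which goes back to Eymard \cite{Eym71} and Herz \cite{Her76}, asks when the algebras for $p$ and $p'$ nevertheless agree. The closest results that we know of are the following.
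\begin{enumerate}
\item[(a)] Oberlin \cite{Obe75} gave an example of a compact group for which they differ. Herz \cite{Her76} showed that the two convolution norms are distinct on every finite nonabelian group, for every $p\neq2$.
\item[(b)] Lohou\'e \cite{Loh80} obtained asymmetric convolution operators on noncompact semisimple Lie groups, and Mantero \cite{Man82} obtained them for the twisted convolution associated with the Heisenberg group.
\item[(c)] Dooley, Gupta and Ricci \cite{DGR00} proved asymmetry, in a strong form, for most connected nonabelian Lie groups.
\end{enumerate}
These results rely on the structure of the groups in question. To our knowledge, no characterization was available even among compact groups, or among discrete amenable groups.

Call a group \emph{virtually abelian} if it has an abelian subgroup of finite index. For $p,q\in(1,\infty)\setminus\{2\}$, we prove the following.
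\begin{enumerate}
\item A locally compact group $G$ satisfies $CV_p(G)=CV_{p'}(G)$, or equivalently $A_p(G)=A_{p'}(G)$, if and only if it is virtually abelian. For every other group, some operator in $F^p_\lambda(G)$ is unbounded on $L^{p'}(G)$ (Theorem~\ref{thm:main}).
\item One has $\|\lambda_p(f)\|=\|\lambda_{p'}(f)\|$ for all $f\in L^1(G)$ if and only if $G$ is abelian (Theorem~\ref{thm:isometric}).
\item For discrete groups, $F^p_\lambda(G_1)$ and $F^q_\lambda(G_2)$ are isometrically isomorphic if and only if $G_1\cong G_2$ and either $q=p$, or $q=p'$ and the groups are abelian (Corollary~\ref{cor:classification}).
\end{enumerate}

The method starts from the argument by which Gardella and Thiel \cite{GT14} recover the pair $\{p,p'\}$ from $F^p_\lambda(\Z)$. They pass to $\Z_2$ by averaging over F{\o}lner sets, and then read off the exponent from a $2\times2$ Hadamard matrix, whose $p$-norm is attained at a point mass. We use the same two ingredients, and exploit the fact that their norming vectors are incompatible. For $p<2$, an average nearly preserves the norm of a vector only if the translates of the vector overlap, and a Hadamard matrix does so only if they are nearly disjoint. This bounds the left convolution norm of certain sums of products of the two. By inserting suitable group elements between the factors, we make the right convolution norm much larger.

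Some infinite groups, such as Tarski monsters, have no infinite amenable subgroup over which to average. For these we argue indirectly. We show that symmetry forces the norms of certain products of positive kernels to grow at most polynomially (Proposition~\ref{prop:polynomial}), and that it also produces such products whose norms grow exponentially (Proposition~\ref{prop:doubling}). The lifting theorem of \cite{GT14} itself enters in Section~4, where we prove (2) and (3).

\medskip

No countability assumptions are made, and subgroups need not be closed. Amenability always refers to the discrete topology. We denote by $\FC(G)$ the normal subgroup of elements with finite conjugacy class. It is amenable, since each of its finitely generated subgroups has a center of finite index.

We regard $\C[G]$ as the algebra of finitely supported measures on $G$, with $G\subseteq\C[G]$. For $f\in\C[G]$, we write $\|f\|_p$ for the $\ell^p$-norm of its coefficients. Absolute values and inequalities in $\C[G]$ are understood coefficientwise, and $\wedge$ denotes the minimum.

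\section{Hadamard matrices over group algebras}

This section contains the constructions that do not involve any symmetry assumption. We fix a locally compact group $G$ and an exponent $p\in(1,2)$.

Set $E=L^p(G)$, with respect to a left Haar measure, and write $f\xi$ for $\lambda_p(f)\xi$. Matrices in $M_d(\C[G])$ act on $E^d$, which carries the norm $\|\xi\|^p=\sum_j\|\xi_j\|^p$. For $\xi\in E^d$ and a contraction $T$ on $E^d$, put
\[
[\xi]=\sum_{j=1}^d|\xi_j|\in E
\qquad\text{and}\qquad
\partial_T(\xi)=\big(\|\xi\|^p-\|T\xi\|^p\big)^{1/p}.
\]
For two contractions $S$ and $T$ we have
\begin{equation}\label{eq:additive}
\partial_{ST}(\xi)^p=\partial_S(T\xi)^p+\partial_T(\xi)^p.
\end{equation}

\begin{eg}\label{eg:W}
Consider
\[
W=2^{-1/p}\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
Up to diagonal isometries and normalization, this is the matrix whose norm is computed in Proposition~3.3 of \cite{GT14}. We need a quantitative description of its norming vectors, that is, of the equality case in Clarkson's inequality. If $u,v\in\C$ and $0<|v|\leq|u|$, concavity of $x\mapsto x^{p/2}$ gives
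\[
\frac{|u+v|^p+|u-v|^p}{2}\leq(|u|^2+|v|^2)^{p/2}\leq|u|^p+\frac p2|u|^{p-2}|v|^2\leq|u|^p+\frac p2|v|^p.
\]
Hence $W$ is a contraction on $E^2$, and
\begin{equation}\label{eq:W}
\Big(1-\frac p2\Big)\big\||\xi_1|\wedge|\xi_2|\big\|^p\leq\partial_W(\xi)^p\qquad\text{for }\xi\in E^2.
\end{equation}
\end{eg}

\begin{df}
A \emph{weight} is an element $b\geq0$ of $\C[G]$ such that $\|b\|_p=1$ and such that the \emph{masses} $b(t)^p$, for $t\in\supp b$, are integer powers of $2$. It has \emph{depth at most $r$} if all masses are at least $2^{-r}$, and it is \emph{uniform} if they are all equal.
\end{df}

We will use the following remark twice. If $\gamma\geq\beta_1\geq\dots\geq\beta_n$ are powers of $2$ and $\sum_i\beta_i\geq\gamma$, then some initial sum $\beta_1+\dots+\beta_k$ equals $\gamma$. Indeed, $\gamma-\beta_1-\dots-\beta_{k-1}$ is always an integer multiple of $\beta_k$.

By iterating $W$, as in the Rudin--Shapiro construction \cite{Rud59}, we attach to every weight a contraction that loses norm whenever the translates of a vector overlap. It will be important that the constant does not depend on where the weight is supported.

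\begin{prop}\label{prop:lift}
Let $r\geq0$ be an integer and set $d=2^r$. There is $K=K(p,r)\geq1$ such that every weight $b$ of depth at most $r$ admits a contraction $H\in M_d(\C[G])$ with the following properties, for all $\xi\in E^d$ and all $i,j$.
\begin{enumerate}
\item $|H_{ij}|=d^{-1/p}b$. In particular, $|(H\xi)_i|\leq d^{-1/p}b[\xi]$.
\item $\big\|d^{-1/p}b[\xi]-|(H\xi)_i|\big\|\leq K\partial_H(\xi)$.
\item If $c\geq0$ is supported in $\supp b$ and $\|c\|_p\leq1$, then $\|c[\xi]\|\leq\|\xi\|+K\partial_H(\xi)$.
\end{enumerate}
\end{prop}

\begin{proof}
For complex numbers $z_1,\dots,z_n$, with $\sigma=\sum_{i<j}|z_i|\wedge|z_j|$, one has
\begin{equation}\label{eq:elementary}
\sum_i|z_i|\leq\max_i|z_i|+\sigma
\qquad\text{and}\qquad
\sum_i|z_i|\leq\Big|\sum_iz_i\Big|+2\sigma.
\end{equation}
We construct, by induction on $r$, a contraction $H$ satisfying (1) and
\begin{equation}\label{eq:overlap}
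\big\||t\xi_j|\wedge|t'\xi_{j'}|\big\|\leq K_0(p,r)\,\partial_H(\xi)
\end{equation}
for all distinct pairs $(t,j)$ and $(t',j')$ in $\supp b\times\{1,\dots,d\}$. This suffices. There are at most $d^2$ such pairs, so (2) follows from the second inequality in \eqref{eq:elementary}. Likewise, (3) follows from the first, because
\[
\Big\|\max_{t,j}c(t)|t\xi_j|\Big\|^p\leq\sum_{t,j}c(t)^p\|\xi_j\|^p\leq\|\xi\|^p.
\]

If $r=0$, then $b$ is a group element and we take $H=b$. Let $r\geq1$, and assume first that $b$ is not a group element. By the remark above, $b=2^{-1/p}(b_0+b_1)$ for disjointly supported weights $b_0,b_1$ of depth at most $r-1$. Let $H_0,H_1$ be the matrices obtained for them by induction. With $W$ acting on $E^{d/2}\oplus E^{d/2}$, set
\[
H=W\diag(H_0,H_1)W.
\]
This is a contraction with blocks $2^{-2/p}(H_0\pm H_1)$, so (1) holds.

Fix $\xi=(\xi^0,\xi^1)$, and put $(\eta^0,\eta^1)=W\xi$ and $\zeta^\alpha=H_\alpha\eta^\alpha$ for $\alpha=0,1$. For $u,v\in E$, write
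\begin{itemize}
\item $u\perp v$ if $\||u|\wedge|v|\|\leq L\partial_H(\xi)$;
\item $u\prec v$ if $|u|\leq L|v|+w$ for some $w\geq0$ with $\|w\|\leq L\partial_H(\xi)$.
\end{itemize}
Here $L$ depends only on $p$ and $r$, and may change from one use to the next. Both relations are invariant under simultaneous left translation, and $\prec$ is transitive. Moreover, $u\prec v$, $u'\prec v'$ and $v\perp v'$ together imply $u\perp u'$. By \eqref{eq:additive}, the loss of norm at each of the three factors of $H$ is controlled by $\partial_H(\xi)$. Using \eqref{eq:W}, the induction hypothesis and \eqref{eq:elementary}, we obtain:
\begin{enumerate}
\item[(i)] $\xi^0_j\perp\xi^1_j$, and therefore $\xi^\beta_j\prec\eta^\alpha_j$, for all $\alpha,\beta,j$.
\item[(ii)] For each $\alpha$, the vectors $t\eta^\alpha_j$, with $t\in\supp b_\alpha$ and $j\leq d/2$, are pairwise in the relation $\perp$. Since the nonzero coefficients of $H_\alpha$ have modulus at least $d^{-2/p}$, it follows that $t\eta^\alpha_j\prec\zeta^\alpha_1$.
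\item[(iii)] $\zeta^0_1\perp\zeta^1_1$.
\end{enumerate}
We have to show that $t\xi^\beta_j\perp t'\xi^{\beta'}_{j'}$ for distinct triples $(t,\beta,j)$ and $(t',\beta',j')$. If $(t,j)=(t',j')$, this is (i). Otherwise it follows from (i) and (ii) when $t$ and $t'$ belong to the same set $\supp b_\alpha$, and from (i), (ii) and (iii) when they do not. This proves \eqref{eq:overlap}.

If $b$ is a group element, take $b_0=b_1=b$ and $H=\diag(H_0,H_1)W$. Then (1) holds, and (i) and (ii) give \eqref{eq:overlap} as before.
\end{proof}

We call $H$ a \emph{lift} of $b$. We next introduce terminology for products in which no overlaps occur.

\begin{df}
Let $Q$ be a normal subgroup of infinite index in $G$.
\begin{enumerate}
\item A product $f_1\cdots f_n$ in $\C[G]$ is \emph{direct modulo $Q$} if the multiplication map $\supp f_1\times\dots\times\supp f_n\to G/Q$ is injective.
\item A finite set $F\subseteq G$ is \emph{$Q$-admissible} if, for all distinct $t,t'\in F$, the image of $t(t')^{-1}$ in $G/Q$ has infinite conjugacy class.
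\end{enumerate}
\end{df}

In a direct product, the support of the last factor can be enlarged by any finite number of points without losing directness, since each new point has to avoid only finitely many cosets. If $\FC(G/Q)$ is trivial, then a finite set is $Q$-admissible precisely when it maps injectively to $G/Q$.

\begin{lma}\label{lma:separate}
Let $Q$ be a normal subgroup of infinite index, let $Z\subseteq G$ be a finite union of cosets of $Q$, let $F$ be $Q$-admissible, and let $N\in\N$. Then there are $h_1,\dots,h_N\in G$ such that the sets
\[
Zh_{k_1}t_1h_{k_2}t_2\cdots h_{k_j}t_j,
\]
indexed by $j\geq0$, by $N\geq k_1>\dots>k_j\geq1$ and by $t_1,\dots,t_j\in F$, are pairwise disjoint.
\end{lma}

In this situation we say that $h_1,\dots,h_N$ \emph{separate} $(Z,F)$.

\begin{proof}
Passing to $G/Q$, we may assume that $Q$ is trivial. Let $N=1$. Only finitely many $h$ satisfy $Z\cap ZhF\neq\emptyset$. If $Zht$ meets $Zht'$ for distinct $t,t'\in F$, then $ht(t')^{-1}h^{-1}\in Z^{-1}Z$. This confines $h$ to finitely many cosets of the centralizer of $t(t')^{-1}$, which has infinite index. By B.~H.~Neumann's lemma \cite{Neu54}, a group is not covered by finitely many cosets of subgroups of infinite index. Hence a suitable $h$ exists.

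For general $N$, choose $h_N$ in this way, and apply induction to $Z\cup Zh_NF$.
\end{proof}

Saeki \cite{Sae90} proved that $\ell^p$ of an infinite group is not closed under convolution. We need an explicit form of this fact, with control of the supports.

\begin{lma}\label{lma:gain}
Let $Q$ be a normal subgroup of infinite index with $\FC(G/Q)$ trivial, and let $M>0$. Then there are weights $a,b$ and an element $c\geq0$ of $\C[G]$ such that
\[
ac\geq Mb,\qquad\|c\|_p\leq1,\qquad\supp c\subseteq\supp b\subseteq\supp a,
\]
and such that $\supp a$ maps injectively to $G/Q$.
\end{lma}

\begin{proof}
Choose a power of two $m\geq2$ with $m^{1/p'}\geq8M$, and set $\nu=4m^2$. There are $s_1,\dots,s_\nu\in G$ such that all words in these letters without inverses and without a repeated letter, including the empty word, are distinct modulo $Q$. Indeed, if $F$ is the set of such words in $s_1,\dots,s_{k-1}$, it suffices to let $s_k$ separate $(FQ,F)$.

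Let $S_n$ be the set of these words of length $n$. For $n<2m$ we have
\[
\nu^n\geq|S_n|=\nu(\nu-1)\cdots(\nu-n+1)\geq\nu^n\Big(1-\frac{n^2}{2\nu}\Big)\geq\frac{\nu^n}2.
\]
Put $c^p=(m\nu^n)^{-1}$ on $S_n$ for $0\leq n<m$, and $c=0$ elsewhere. Put $a^p=(2m\nu^n)^{-1}$ on $S_n$ for $0\leq n<2m$. Both have total mass at most $1$. We complete $a$ to a weight by adding points from new cosets of $Q$, each with mass $(2m\nu^{2m-1})^{-1}$.

For $t\in S_n$, set
\[
\beta(t)=\begin{cases}m^{-3}\nu^{-n}&\text{if }0\leq n<m,\\4m^{-1}\nu^{-n}&\text{if }m\leq n<2m.\end{cases}
\]
When the words are listed by increasing length, the values of $\beta$ form a nonincreasing sequence of powers of $2$. Words of length less than $m$ contribute at most $m^{-2}$ to its sum, and the others contribute at least $2$. Thus some initial segment has sum $1$, and it contains $\supp c$. Let $b^p=\beta$ on this segment and $b=0$ elsewhere.

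A word $t\in S_n$ with $n<2m$ can be cut in $\min(n+1,m)$ ways into a prefix and a suffix of length less than $m$. Hence
\[
(ac)(t)\geq\min(n+1,m)\,(2m^2\nu^n)^{-1/p}.
\]
For $t\in\supp b$, the ratio $(ac)(t)/b(t)$ is therefore at least $(m/2)^{1/p}$ if $n<m$, and at least $m(8m)^{-1/p}$ if $n\geq m$. Both numbers are at least $m^{1/p'}/8\geq M$.
\end{proof}

\section{Asymmetry properties}

We now examine what equivalence of the convolution norms for $p$ and $p'$ implies about the group. Until Theorem~\ref{thm:main}, we keep the exponent $p\in(1,2)$ and the notation of Section~2.

Let $E_R$ be the $L^p$-space of a right Haar measure on $G$. Then $\C[G]$ acts on $E_R$ from the right, through the isometries $(ys)(x)=y(xs^{-1})$. For $f\in\C[G]$, let $\|f\|_L$ be its norm as an operator on $E$, and let $\|f\|_R$ be its norm as an operator on $E_R$. With $\check f(s)=f(s^{-1})$, inversion on $G$ and duality give
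\[
\|f\|_L=\|\lambda_p(f)\|\qquad\text{and}\qquad\|f\|_R=\|\lambda_p(\check f)\|=\|\lambda_{p'}(f)\|.
\]

\begin{df}
Let $C\geq1$. We say that $G$ is \emph{$C$-symmetric} if
\[
C^{-1}\|f\|_L\leq\|f\|_R\leq C\|f\|_L\qquad\text{for all }f\in\C[G].
\]
\end{df}

A \emph{test vector} is either an element of $C_c(G)$ with the norm of $E_R$, or an element of $\C[G]$ with the $\ell^p$-norm. In both cases $\|yf\|\leq\|y\|\|f\|_R$. For $y\in\C[G]$, this follows by applying $f$ to $1_Vy\in E_R$, where $V$ is a compact neighborhood of the identity so small that the finitely many translates involved are disjoint.

If $y\geq0$ and $b$ is a weight, then $\|yb\|^p\geq\sum_tb(t)^p\|yt\|^p=\|y\|^p$. The norm of a positive operator can be computed on positive vectors, so
\begin{equation}\label{eq:monotone}
\|Xb\|_R\geq\|X\|_R\qquad\text{for all }X\geq0\text{ in }\C[G]\text{ and all weights }b.
\end{equation}

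We first deal with finite conjugacy classes. The upper estimate in the next proof is the usual telescoping argument for martingales in uniformly convex spaces; compare \cite{Pis75}.

\begin{prop}\label{prop:FC}
If $G$ is $C$-symmetric, then $\FC(G)$ is virtually abelian.
\end{prop}

\begin{proof}
Suppose that it is not, and fix $N\in\N$. The centralizer in $\FC(G)$ of a finite subset has finite index, so it is nonabelian. We can therefore choose $x_1,g_1,\dots,x_N,g_N$ such that $x_kg_k\neq g_kx_k$, while $x_k$ and $g_k$ commute with $x_j$ and $g_j$ for $j\neq k$. Let $A$ be the abelian group generated by $x_1,\dots,x_N$, with the discrete topology. Given a character $\chi$ of $A$, set
\[
P_k=\tfrac12\big(1+\overline{\chi(x_k)}x_k\big)
\qquad\text{and}\qquad
f=\sum_{k=1}^Ng_k(1-P_k)P_{k-1}\cdots P_1.
\]
By \cite{BCL94}, all $u,v\in E$ satisfy
\[
\Big\|\frac{u+v}2\Big\|^2+(p-1)\Big\|\frac{u-v}2\Big\|^2\leq\frac{\|u\|^2+\|v\|^2}2.
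\]
Thus $(p-1)\|(1-P_k)\xi\|^2\leq\|\xi\|^2-\|P_k\xi\|^2$ for $\xi\in E$. Telescoping and the Cauchy--Schwarz inequality give $\|f\|_L\leq(N/(p-1))^{1/2}$.

Let $(\Phi_n)_n$ be a F{\o}lner sequence in $A$, and put $y_n=|\Phi_n|^{-1/p}\sum_{t\in\Phi_n}\overline{\chi(t)}\,t$. These are unit test vectors, and $\|y_ns-\chi(s)y_n\|\to0$ for $s\in A$. The $k$-th summand of $y_nf$ equals $y_nP_1\cdots P_{k-1}g_k(1-P_k)$, and it is supported in $Ag_kA$. These double cosets are disjoint, because $x_k$ commutes with every element of $Ag_jA$ for $j\neq k$, and with no element of $Ag_kA$. With $c_k=x_k^{-1}g_kx_kg_k^{-1}\neq1$, the norm of the $k$-th summand converges to
\[
\tau_k=\lim_{n\to\infty}\tfrac12\|y_n-y_nc_k\|=
\begin{cases}2^{1/p-1}&\text{if }c_k\notin A,\\\frac12|1-\chi(c_k)|&\text{if }c_k\in A.\end{cases}
\]
In the first case $\tau_k^p\geq1/2$. In the second, $\tau_k^p\geq\tau_k^2$, and the mean of $\tau_k^2$ over all characters is $1/2$. Hence, for some $\chi$, we have $\|f\|_R^p\geq\sum_k\tau_k^p\geq N/2$. It follows that $(N/2)^{1/p}\leq C(N/(p-1))^{1/2}$, which fails for large $N$.
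\end{proof}

The following lemma turns symmetry into information about orbits in $E^d$. It is the basis of both growth estimates.

\begin{lma}\label{lma:orbit}
Assume that $G$ is $C$-symmetric, and let $Q$ be a normal subgroup of infinite index. Let $F=F_1\sqcup\dots\sqcup F_d$ be $Q$-admissible, and let $T\in M_d(\C[G])$ be a contraction with
\[
\supp T_{ij}\subseteq F_i\qquad\text{and}\qquad\|T_{ij}\|_p^p=1/d\qquad\text{for all }i,j.
\]
Let $X\in\C[G]$, let $y$ be a unit test vector, and let $Z$ be a finite union of cosets of $Q$ containing $\supp(yX)$. Suppose that $h_1,\dots,h_N$ separate $(Z,F)$. Then there is a unit vector $\xi^{(0)}\in E^d$ such that the vectors $\xi^{(k)}=h_kT\xi^{(k-1)}$ satisfy
\[
\Big\|X\sum_{k=1}^N\xi^{(k)}_1\Big\|\geq\frac1{2C}\Big(\frac Nd\Big)^{1/p}\|yX\|
\qquad\text{and}\qquad
\sum_{k=0}^N\partial_T(\xi^{(k)})^p\leq1.
\]
\end{lma}

\begin{proof}
Consider
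\[
w=\sum_{k=1}^N(h_kT\cdots h_1T)_{11}\in\C[G].
\]
Its $k$-th summand is the sum of the $d^{k-1}$ elements $h_kT_{1i_{k-1}}h_{k-1}T_{i_{k-1}i_{k-2}}\cdots h_1T_{i_11}$. Expand each of these as a linear combination of words $h_kt_k\cdots h_1t_1$ with $t_l\in F$. The letters $t_l$ determine the indices $i_l$, so no word occurs twice. The translates of $Z$ by distinct words are disjoint. Therefore
\[
\|yXw\|^p=\|yX\|^p\sum_{k=1}^Nd^{k-1}d^{-k}=\frac Nd\|yX\|^p.
\]
This gives $\|Xw\|_L\geq C^{-1}\|Xw\|_R\geq C^{-1}(N/d)^{1/p}\|yX\|$. Choose a unit vector $\eta\in E$ with $\|Xw\eta\|\geq\frac12\|Xw\|_L$, and set $\xi^{(0)}=(\eta,0,\dots,0)$. Then $\sum_{k=1}^N\xi^{(k)}_1=w\eta$, which proves the first inequality. The second follows by telescoping, as each $h_k$ is an isometry.
\end{proof}

\begin{prop}\label{prop:polynomial}
Assume that $G$ is $C$-symmetric. Let $r\in\N$, and set $d=2^r$ and $\delta=\frac1p-\frac1{p'}>0$. There is a constant $K_1=K_1(p,r,C)$ with the following property.

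Let $Q$ be a normal subgroup of infinite index. Let $b_1,\dots,b_n$ be weights of depth at most $r$, and let $e_1,\dots,e_n$ be uniform weights on $d$ points. Put $B_0=1$ and $B_l=e_1b_1\cdots e_lb_l$, and let $\Lambda\geq\max_{0\leq l\leq n}\|B_l\|_L$. Suppose that
\begin{enumerate}
\item the product $e_1b_1\cdots e_nb_n$ is direct modulo $Q$ and has $Q$-admissible support;
\item some unit test vector $y$, supported in finitely many cosets of $Q$, satisfies $\|yB_n\|\geq\Lambda/(2C)$.
\end{enumerate}
Then $\Lambda\leq K_1n^{1/\delta}$.
\end{prop}

\begin{proof}
Let $K$ be the constant in Proposition~\ref{prop:lift}, and let $H_l\in M_d(\C[G])$ be a lift of $b_l$. Write $e_l=d^{-1/p}\sum_{i=1}^dg_{l,i}$, and set
\[
T_l=\diag(g_{l,1},\dots,g_{l,d})H_l\qquad\text{and}\qquad T=T_1\cdots T_n.
\]
Let $F_i$ consist of the elements of $F=\supp B_n$ whose first factor is $g_{1,i}$. By directness and part~(1) of Proposition~\ref{prop:lift}, the element $|T_{ij}|$ is the restriction of $B_n$ to $F_i$. So $\|T_{ij}\|_p^p=1/d$, and $T$ satisfies the hypotheses of Lemma~\ref{lma:orbit}.

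We claim that
\begin{equation}\label{eq:detect}
\|B_n[\xi]\|\leq d\|\xi\|+dKn\Lambda\,\partial_T(\xi)\qquad\text{for all }\xi\in E^d.
\end{equation}
Put $\eta^{(n)}=\xi$ and $\eta^{(l-1)}=T_l\eta^{(l)}$. By part~(2) of Proposition~\ref{prop:lift} and \eqref{eq:additive},
\[
\big\|e_lb_l[\eta^{(l)}]-[\eta^{(l-1)}]\big\|\leq dK\partial_{H_l}(\eta^{(l)})\leq dK\partial_T(\xi).
\]
Moreover, $\|[\eta^{(0)}]\|\leq d\|\xi\|$ and
\[
B_n[\xi]=[\eta^{(0)}]+\sum_{l=1}^nB_{l-1}\big(e_lb_l[\eta^{(l)}]-[\eta^{(l-1)}]\big).
\]
This proves \eqref{eq:detect}.

Let $N$ be the least integer with $N^\delta\geq8C^2d^2Kn$. Apply Lemmas~\ref{lma:separate} and~\ref{lma:orbit} with $X=B_n$. Since $|\xi^{(k)}_1|\leq[\xi^{(k)}]$, the claim and H\"older's inequality yield
\[
\frac{\Lambda}{4C^2}\Big(\frac Nd\Big)^{1/p}\leq\sum_{k=1}^N\big\|B_n[\xi^{(k)}]\big\|\leq dN+dKn\Lambda N^{1/p'}.
\]
By the choice of $N$, the last term is at most half of the left-hand side. Hence $\Lambda\leq8C^2d^2N$, and the result follows.
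\end{proof}

F{\o}lner sets now dispose of all groups except those with a very special discrete quotient.

\begin{cor}\label{cor:structure}
Assume that $G$ is $C$-symmetric and not virtually abelian. Then $G$ has an open normal subgroup $Q$ of infinite index such that $\FC(G/Q)$ is trivial.
\end{cor}

\begin{proof}
Write $D=\FC(G)$. We claim that every amenable subgroup of $G/D$ is finite. Otherwise, the preimage $A$ of an infinite one is amenable. Given $n$, choose uniform weights $e_l,b_l$, each on two points of $A$, such that $B_n=e_1b_1\cdots e_nb_n$ is direct modulo $D$. Then $\supp B_n$ is admissible for the trivial subgroup. Set $\Lambda=\|B_n\|_1=4^{n/p'}$, which dominates $\|B_l\|_L$ for $l\leq n$. The normalized indicator $y\in\C[A]$ of a suitable F{\o}lner set satisfies $\|yt-y\|\leq1/2$ for all $t\in\supp B_n$, and so $\|yB_n\|\geq\Lambda/2$. Proposition~\ref{prop:polynomial}, applied with $r=1$ and the trivial subgroup, gives $4^{n/p'}\leq K_1n^{1/\delta}$ for every $n$. This is absurd, and the claim follows.

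In particular, $\FC(G/D)$ is finite. Let $Q$ be its preimage in $G$. Since $Q/D$ is finite, the group $\FC(G/Q)$ is trivial, and every amenable subgroup of $G/Q$ is finite. By Proposition~\ref{prop:FC}, the group $Q$ is virtually abelian, so it has infinite index. Its closure $\overline Q$ is also virtually abelian. Thus $\overline Q/Q$ is a finite normal subgroup of $G/Q$, and it must be trivial.

We have shown that $G/Q$ is a locally compact group without infinite abelian subgroups. By the Gleason--Yamabe theorem \cite{MZ55}, it has an open subgroup $L$ containing a compact normal subgroup $L_0$ such that $L/L_0$ is a Lie group. Zelmanov \cite{Zel92} proved that every infinite compact group has an infinite abelian subgroup. Hence $L_0$ is finite, and $L$ is a Lie group. It has no nontrivial one-parameter subgroups, so it is discrete. Therefore $Q$ is open.
\end{proof}

It remains to find a substitute for F{\o}lner sets. The next result extracts one from the symmetry assumption itself. The essential point is that the depth does not depend on $X$.

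\begin{prop}\label{prop:doubling}
Assume that $G$ is $C$-symmetric. Let $Q$ be an open normal subgroup of infinite index with $\FC(G/Q)$ trivial. Then there is $r_0\in\N$ with the following property. For every nonzero $X\geq0$ in $\C[G]$ whose support maps injectively to $G/Q$, there is a weight $U$ of depth at most $r_0$ such that $XU$ is direct modulo $Q$ and
\[
\|XU\|_R\geq2\|X\|_R.
\]
\end{prop}

\begin{proof}
We first make the following choices, none of which involves $X$.
\begin{itemize}
\item Let $a,b,c$ be given by Lemma~\ref{lma:gain} for $M=32C^2$. Choose $r$ such that $a$ and $b$ have depth at most $r$, and put $d=2^r$.
\item Let $H\in M_d(\C[G])$ be a lift of $b$, with the constant $K$ of Proposition~\ref{prop:lift}.
\item Choose a uniform weight $e=d^{-1/p}\sum_{i=1}^dg_i$ such that $ea$ is direct modulo $Q$. Put $F_i=g_i\supp a$, $F=\bigcup_iF_i$ and $T=\diag(g_1,\dots,g_d)H$.
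\item Choose an integer $J\geq K^p$ and a power of two $N>J$ with $(N/d)^{1/p}\geq8C^2J$. Put $r_0=2rN+\log_2N$.
\end{itemize}
Since $\supp b\subseteq\supp a$, the set $F$ and the matrix $T$ satisfy the hypotheses of Lemma~\ref{lma:orbit}.

Now let $X$ be given. Choose a unit vector $y\in C_c(G)$ with $\|yX\|\geq\frac12\|X\|_R$. As $Q$ is open, some finite union $Z$ of its cosets contains both $\supp(yX)$ and $\supp X$. Let $h_1,\dots,h_N$ separate $(Z,F)$, and let $\xi^{(0)},\dots,\xi^{(N)}$ be the vectors provided by Lemma~\ref{lma:orbit}. There is $l$ with $0\leq l<J$ such that
\[
\partial_H(\xi^{(l)})=\partial_T(\xi^{(l)})\leq J^{-1/p}\leq1/K.
\]
By part~(3) of Proposition~\ref{prop:lift},
\begin{equation}\label{eq:input}
\big\|c[\xi^{(l)}]\big\|\leq2.
\end{equation}
The terms with $k\leq l$ contribute at most $J\|X\|_L\leq JC\|X\|_R$ to the norm of $X\sum_k\xi^{(k)}_1$. The choice of $N$ therefore gives
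\begin{equation}\label{eq:tail}
\Big\|X\sum_{k=l+1}^N\xi^{(k)}_1\Big\|\geq\frac1{8C}\Big(\frac Nd\Big)^{1/p}\|X\|_R.
\end{equation}

By part~(1) of Proposition~\ref{prop:lift}, we have
\[
|\xi^{(k)}_1|\leq d^{-1/p}h_kg_1b[\xi^{(k-1)}]
\qquad\text{and}\qquad
[\xi^{(k)}]\leq h_keb[\xi^{(k-1)}].
\]
For $k>l$, it follows that
\[
|\xi^{(k)}_1|\leq d^{-1/p}(h_kg_1b)(h_{k-1}eb)\cdots(h_{l+1}eb)[\xi^{(l)}],
\]
where only the first parenthesis is present if $k=l+1$. Let $V_k\in\C[G]$ be the product of these parentheses, with the rightmost factor $b$ replaced by $a$. Since $b\leq M^{-1}ac$, we get
\[
|\xi^{(k)}_1|\leq d^{-1/p}M^{-1}V_k\,c[\xi^{(l)}].
\]
Set $U_0=N^{-1/p}\sum_{k=l+1}^NV_k$. Using $X\geq0$ together with \eqref{eq:input} and \eqref{eq:tail}, we obtain
\[
\frac1{8C}\|X\|_R\leq\frac2M\|XU_0\|_L\leq\frac{2C}M\|XU_0\|_R.
\]
Thus $\|XU_0\|_R\geq2\|X\|_R$.

The element $U_0$ is a linear combination of words $h_kt_k\cdots h_{l+1}t_{l+1}$ with $t_i\in F$. The products $ea$ and $eb$ are direct, and the translates of $Z$ by distinct words are disjoint. Consequently, the $V_k$ are disjointly supported weights of depth at most $2rN$, and $XU_0$ is direct modulo $Q$. The masses of $U_0$ are powers of $2$, each at least $2^{-r_0}$, and their sum is $(N-l)/N$. Add $l$ further points of mass $1/N$, keeping the product with $X$ direct. The resulting weight $U$ dominates $U_0$, so it has the required properties.
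\end{proof}

We can now prove the main result. An operator on $L^p(G)$ is said to be \emph{bounded on $L^{p'}(G)$} if its restriction to $C_c(G)$ extends to a bounded operator on that space. The equality $CV_p(G)=CV_{p'}(G)$ is understood in this sense.

\begin{thm}\label{thm:main}
For a locally compact group $G$ and $p\in(1,\infty)\setminus\{2\}$, the following conditions are equivalent.
\begin{enumerate}
\item $G$ is virtually abelian.
\item $CV_p(G)=CV_{p'}(G)$.
\item $A_p(G)=A_{p'}(G)$.
\item Every operator in $F^p_\lambda(G)$ is bounded on $L^{p'}(G)$.
\item The norms $\|\lambda_p(\cdot)\|$ and $\|\lambda_{p'}(\cdot)\|$ are equivalent on $L^1(G)$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). Taking a closure, we find an open abelian subgroup $A$ with finitely many left cosets $s_1A,\dots,s_nA$. With respect to $L^p(G)=\bigoplus_i\lambda_p(s_i)L^p(A)$, an element of $CV_p(G)$ is a matrix with entries in $CV_p(A)=CV_{p'}(A)$. It is therefore bounded on $L^{p'}(G)$. The same decomposition writes an element of $A_p(G)$ as a finite sum of two-sided translates of elements of $A_p(A)=A_{p'}(A)$, extended by zero. Such a sum belongs to $A_{p'}(G)$. Exchanging $p$ and $p'$, we obtain (2) and (3).

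Clearly (2) implies (4). If (4) holds, the closed graph theorem gives $C$ with $\|\lambda_{p'}(f)\|\leq C\|\lambda_p(f)\|$ for $f\in L^1(G)$. Pushing measures forward under inversion exchanges the two norms, so (5) follows. If (3) holds, then the norms of $A_p(G)$ and $A_{p'}(G)$ are equivalent, again by the closed graph theorem. Since $\|\lambda_p(f)\|$ is the supremum of $|\int fu|$ over the unit ball of $A_p(G)$, and similarly for $p'$, this also gives (5).

Assume (5). We may suppose that $p<2$. Multiplying by a contractive approximate identity of $L^1(G)$ extends the equivalence of norms to $\C[G]$, so $G$ is $C$-symmetric for some $C$. Suppose that $G$ is not virtually abelian. Let $Q$ be as in Corollary~\ref{cor:structure}, and let $r_0$ be as in Proposition~\ref{prop:doubling}.

Starting with $B_0=1$, we construct products $B_n=e_1b_1\cdots e_nb_n$ that are direct modulo $Q$. Given $B_{n-1}$, choose a uniform weight $e_n$ on $2^{r_0}$ points such that $B_{n-1}e_n$ is direct. Let $b_n$ be the weight obtained from Proposition~\ref{prop:doubling} for $X=B_{n-1}e_n$. By \eqref{eq:monotone},
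\[
\|B_n\|_R\geq2\|B_{n-1}e_n\|_R\geq2\|B_{n-1}\|_R.
\]
Hence $\Lambda=C\|B_n\|_R$ is at least $2^n$, and it dominates $\|B_l\|_L$ for all $l\leq n$. Choose a unit vector $y\in C_c(G)$ with $\|yB_n\|\geq\frac12\|B_n\|_R$. Its support meets finitely many cosets of the open subgroup $Q$, and $\supp B_n$ is $Q$-admissible. Proposition~\ref{prop:polynomial} now gives
\[
2^n\leq K_1(p,r_0,C)\,n^{1/\delta}\qquad\text{for all }n\in\N.
\]
This contradiction proves (1).
\end{proof}

The theorem concerns conjugate exponents only. For $p<2<q<p'$, our argument does not decide which groups admit a convolution operator that is bounded on $L^p$ and unbounded on $L^q$. Such operators are constructed in \cite{DGR00} for the Lie groups considered there.

\section{An application: When is \texorpdfstring{$F^p_\lambda(G)$}{Fp(G)} isometrically isomorphic to \texorpdfstring{$F^{p'}_\lambda(G)$}{Fp'(G)}?}

Theorem~\ref{thm:main} reduces this question to virtually abelian groups, and F{\o}lner averaging reduces it further to finite groups. We use the following three results, where $q\in(1,\infty)$ and $\Gamma$ is a countable discrete group.
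\begin{enumerate}
\item[(a)] If $\Gamma$ is amenable and $\pi$ is an isometric representation of $\Gamma$ on an $L^q$-space, then $\|\pi(f)\|\leq\|f\|_{F^q_\lambda(\Gamma)}$ for all $f\in\C[\Gamma]$. This is the transference theorem of \cite{CW77}.
\item[(b)] If $\Gamma_0$ is an amenable normal subgroup of finite index, then the natural homomorphism $F^q_\lambda(\Gamma)\to F^q_\lambda(\Gamma/\Gamma_0)$ is a metric quotient map. This is Theorem~2.5 in \cite{GT14}.
\item[(c)] If $\Gamma$ is finite and nonabelian and $q\neq2$, then the norms of $F^q_\lambda(\Gamma)$ and $F^{q'}_\lambda(\Gamma)$ on $\C[\Gamma]$ are not equal \cite{Her76}.
\end{enumerate}

\begin{thm}\label{thm:isometric}
Let $G$ be a locally compact group and let $p\in(1,\infty)\setminus\{2\}$. Then $\|\lambda_p(f)\|=\|\lambda_{p'}(f)\|$ for all $f\in L^1(G)$ if and only if $G$ is abelian.
\end{thm}

\begin{proof}
The equality is classical for abelian groups. Conversely, suppose that it holds. As before, it extends to $\C[G]$, and $G$ is virtually abelian by Theorem~\ref{thm:main}. Assume that two elements of $G$ do not commute, and let $\Gamma$ be the group they generate, with the discrete topology.

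For $f\in\C[\Gamma]$ and $q\in(1,\infty)$, the norm of $f$ on $L^q(G)$ equals $\|f\|_{F^q_\lambda(\Gamma)}$. One inequality is (a). For the other, apply $f$ to $\sum_sy(s)1_{sV}$, where $y\in\C[\Gamma]$ and $V$ is a sufficiently small compact neighborhood of the identity. Thus the norms of $F^p_\lambda(\Gamma)$ and $F^{p'}_\lambda(\Gamma)$ agree on $\C[\Gamma]$.

Being finitely generated and virtually abelian, $\Gamma$ is residually finite. It therefore has a finite nonabelian quotient $\Gamma/\Gamma_0$. By (b), the norms of $F^p_\lambda(\Gamma/\Gamma_0)$ and $F^{p'}_\lambda(\Gamma/\Gamma_0)$ are the same quotient norm. This contradicts (c).
\end{proof}

Gardella and Thiel \cite{GT22} showed that, for $p,q\neq2$, an isometric isomorphism between $F^p_\lambda(G_1)$ and $F^q_\lambda(G_2)$ can exist only if $G_1\cong G_2$ and $q\in\{p,p'\}$. For discrete groups, we can now say exactly when the case $q=p'$ occurs.

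\begin{cor}\label{cor:classification}
Let $G_1$ and $G_2$ be discrete groups, and let $p,q\in(1,\infty)\setminus\{2\}$. The Banach algebras $F^p_\lambda(G_1)$ and $F^q_\lambda(G_2)$ are isometrically isomorphic if and only if $G_1\cong G_2$ and either $q=p$, or $q=p'$ and $G_1$ is abelian.
\end{cor}

\begin{proof}
The conditions are sufficient. By the result just quoted, it remains to show that a discrete group $G$ is abelian whenever there is an isometric isomorphism $\varphi\colon F^p_\lambda(G)\to F^{p'}_\lambda(G)$.

Every invertible isometry of $\ell^{p'}(G)$ is a permutation of the coordinates followed by multiplication by unimodular scalars \cite{Lam58}. If it commutes with right translations, it is therefore a scalar multiple of a left translation. The same holds on $\ell^p(G)$. Hence $\varphi(s)=\chi(s)\alpha(s)$ for $s\in G$, where $\chi$ is a character and $\alpha$ is an automorphism of $G$. On $\ell^{p'}(G)$, the map $s\mapsto\chi(s)\alpha(s)$ is implemented by conjugation with the isometry $\delta_t\mapsto\chi(t)\delta_{\alpha(t)}$. It follows that
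\[
\|\lambda_p(f)\|=\|\lambda_{p'}(\varphi(f))\|=\|\lambda_{p'}(f)\|
\]
for all $f\in\ell^1(G)$, and Theorem~\ref{thm:isometric} shows that $G$ is abelian.
\end{proof}

\end{document}
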